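\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\title[Stability of the CR Yamabe constant]
{Sharp stability of the CR Yamabe constant\\ and a sphere theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\renewcommand\a{\alpha}
\renewcommand\b{\beta}
\newcommand\g{\gamma}
\newcommand\e{\varepsilon}
\newcommand\U{\Upsilon}
\newcommand\pa{\partial}
\newcommand\ol{\overline}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\tr{\operatorname{tr}}
\newcommand\re{\operatorname{Re}}
\newcommand\lct{\operatorname{lct}}
\newcommand\hvol{\widehat{\operatorname{vol}}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
The CR Yamabe constant is a global CR invariant which is maximized by the standard sphere. We prove that a compact strictly pseudoconvex CR manifold of dimension at least five bounds a smooth complete K\"ahler--Einstein manifold if its Yamabe constant exceeds a threshold given by volumes of singularities. The square of the Bochner tensor of this metric is bounded pointwise by a multiple of the Yamabe deficit. The exponent is optimal, and so is the threshold in dimension five. As a consequence, a simply connected CR manifold with nearly maximal Yamabe constant is contactomorphic to the standard sphere.
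\end{abstract}
\maketitle

\section{Introduction}
One reason to construct global CR invariants is to recognize a CR manifold, and above all the sphere, from a few numbers. In dimension three this can be done with the {\it total $Q'$-curvature}. Case--Yang proved that, under positivity assumptions, it is maximized exactly by the sphere \cite{CY1}. They also proved that a universally embeddable CR three-manifold with nonnegative Yamabe constant and positive total $Q'$-curvature is contactomorphic to a quotient of the standard sphere \cite{CY2}.

In dimension five, Marugame \cite{Mar} showed that the global secondary CR invariants are spanned by the total $Q'$-curvature \cite{H}, the total $\mathcal{I}'$-curvature \cite{CG}, and the integral of a cubic polynomial in the Chern--Moser tensor. However, the total $Q'$-curvature loses its extremal property. On the Reinhardt hypersurface of \cite[\S3.3]{Mar}, the formulas there give scalar curvature $1$ and $Q'=1/108$, so its finite covers have positive Yamabe constant and arbitrarily large total $Q'$-curvature.

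A global invariant which is extremal at the sphere in every dimension is the {\it CR Yamabe constant}. For a compact connected strictly pseudoconvex CR manifold $M$ of dimension $2n+1$, we normalize it as
\[
y(M):=\inf_\theta\frac{\int_M R\,\theta\wedge(d\theta)^n}
{2\pi n(n+1)\bigl(\int_M\theta\wedge(d\theta)^n\bigr)^{n/(n+1)}},
\]
where $R$ is the Tanaka--Webster scalar curvature. Jerison--Lee \cite{JL1, JL2} proved that $y(M)\le y(S^{2n+1})=1$. The strict inequality was obtained in \cite{JL3} for non-spherical manifolds with $n\ge2$, and in \cite{CCY} for a large class of spherical ones.

In this paper, we prove that the deficit $1-y(M)$ controls the geometry of the complex manifold bounded by $M$. The {\it Cheng--Yau metric} is the complete K\"ahler metric with $\Ric(\omega)=-(n+2)\omega$. Its {\it Bochner tensor} $B$ is the difference between its curvature tensor and the curvature tensor of constant holomorphic sectional curvature with the same Ricci tensor. Let $\nu_n$ be the supremum of $\hvol(x)/d^d$ over all singular klt points $x$ of dimension $d\le n+1$, where $\hvol$ is the normalized volume. It is known that $\nu_n<1$ and $\nu_2=16/27$; see \S\ref{fillings}.

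\begin{thm}\label{main-thm}
For $n\ge2$ and $\delta>0$ there is a constant $C>0$ with the following property. Let $M$ be a compact connected strictly pseudoconvex CR manifold of dimension $2n+1$ with $y(M)^{n+1}\ge\nu_n+\delta$. Then $M$ is the boundary of a compact complex manifold whose interior $X$ carries the Cheng--Yau metric, and
\[
\sup_X|B|^2\le C\bigl(1-y(M)\bigr), \qquad
\operatorname{inj}(X)\ge C^{-1}\log\frac{1}{1-y(M)}.
\]
\end{thm}

There is no assumption on the curvature or the topology of $M$, and $M$ need not admit a pseudo-Einstein contact form. The exponent in the first estimate is optimal, and so is the threshold $16/27$ in dimension five; see \S\ref{examples}. Theorem \ref{main-thm} gives a sphere theorem in all dimensions at least five:

\begin{thm}\label{sphere-thm}
For $n\ge2$ there is $\e_n>0$ such that, if $M$ is a compact connected strictly pseudoconvex CR manifold of dimension $2n+1$ with $y(M)>1-\e_n$, then one of the following holds:
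\begin{enumerate}[\rm(i)]
\item $M$ can be deformed to the standard sphere through strictly pseudoconvex CR structures, and hence is contactomorphic to it;
\item $M$ is diffeomorphic to $S^1\times S^{2n}$;
\item $\pi_1(M)$ surjects onto a non-elementary torsion-free hyperbolic group.
\end{enumerate}
In particular, {\rm(i)} holds if $\pi_1(M)$ is finite.
\end{thm}

Thus the Yamabe constants of all CR structures on exotic contact spheres are uniformly bounded away from $1$. Some condition on $\pi_1(M)$ is necessary for (i), since attaching thin $1$-handles to the sphere gives Yamabe constants arbitrarily close to $1$; see \cite{D}. Our constants $C$ and $\e_n$ are not explicit.

The closest earlier result is the pinching theorem of Li--Qing--Shi \cite{LQS} for a given conformally compact Einstein manifold whose boundary has nearly maximal Yamabe constant. Its proof, which builds on \cite{DJ}, uses the Bishop--Gromov inequality, and this inequality is not sharp on complex hyperbolic space. We replace it by a sequence of sharp Sobolev inequalities (Proposition \ref{sobolev}), obtained by comparing the Yamabe constants of sphere bundles over $X$ in consecutive dimensions. Each comparison is a CR counterpart of the inequality of Gursky--Han \cite{GH} in the sharp form of Wang--Wang \cite{WW}, and rests on a divergence identity in the spirit of \cite{JL2}. The relation between the scalar curvature of $M$ and analysis on $X$ was studied earlier by Li--Wang \cite{LW}. We detect $B$ with radial test functions, as Aubin did for the Weyl tensor. The smoothness of $X$ is proved separately, by a Monge--Amp\`ere argument suggested by the convexity of the K-energy \cite{BB}.

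\section{Preliminaries}
We set $N:=n+1\ge3$ and $d^c:=(i/2)(\ol\pa-\pa)$. For a K\"ahler form $\omega=ig_{j\ol k}dz^j\wedge d\ol z^k$ in dimension $N$, we write
\[
\Delta:=g^{j\ol k}\pa_j\pa_{\ol k},\quad |\pa u|^2:=u_ju^j,\quad
\Ric:=-dd^c\log\det g,\quad d\mu:=(2\pi)^{-N}\omega^N.
\]
Indices on functions denote covariant derivatives. Distances are normalized so that $dd^c|z|^2$ gives the Euclidean distance.

\subsection{Pseudo-hermitian geometry and the Yamabe constant}\label{yamabe}
We use the conventions of \cite{Mar} and put $dv_\theta:=(2\pi)^{-N}\theta\wedge(d\theta)^n$. For $\widehat\theta=e^\U\theta$ we have
\begin{equation}\label{R-trans}
e^\U\widehat R=R+N\Delta_b\U-nN|\pa_b\U|^2,
\end{equation}
where $\Delta_b=-\nabla_\a\nabla^\a-\nabla^\a\nabla_\a$ and $|\pa_b\U|^2=\U_\a\U^\a$. For a real $2$-form $\eta$, define $\tr_\theta\eta$ by $(\tr_\theta\eta)\,\theta\wedge(d\theta)^n=n\,\eta\wedge\theta\wedge(d\theta)^{n-1}$. Then $R^\eta:=R-\tr_\theta\eta$ also satisfies \eqref{R-trans}. Hence the infimum of
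\[
\mathcal{E}(w):=\int_M\Bigl(\frac{4}{n^2}|\pa_bw|^2+\frac{R^\eta}{nN}w^2\Bigr)dv_\theta
\]
over $\|w\|_{2N/n}=1$ is independent of $\theta$. We call it the {\it twisted Yamabe constant}. It equals $y(M)$ when $\eta=0$.

If this constant is less than $1$, it is attained by a smooth positive function. The same is true of the infimum over functions invariant under a torus which preserves the data. Indeed, Darboux charts and the sharp inequality of \cite{JL2} give $\|w\|_{2N/n}^2\le(1+\e)\mathcal{E}(w)+C_\e\|w\|_2^2$, so a minimizing sequence has a convergent subsequence by the Brezis--Lieb lemma. An invariant minimizer solves the Euler--Lagrange equation, as we see by averaging test functions. Regularity and positivity follow from \cite[\S5]{JL1}.

Suppose that $M=\{\rho=0\}\subset\mathbb{C}^N$ locally, with $\rho>0$ on the pseudoconvex side, and let $\theta=-d^c\rho$. Let $\{Z_\a, Z_\infty=\xi\}$ be a Graham--Lee frame: $Z_\a\rho=0$, $\xi\rho=1$ and $-\xi\lrcorner\,\pa\ol\pa\rho=\kappa\,\ol\pa\rho$. The function $\kappa$ is the {\it transverse curvature}. By Li--Luk \cite{LL},
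\begin{equation}\label{li-luk}
R=nN\kappa-\tr_\theta dd^c\log J[\rho],\qquad
J[\rho]:=(-1)^N\det\begin{pmatrix}\rho&\rho_{\ol k}\\ \rho_j&\rho_{j\ol k}\end{pmatrix}.
\end{equation}
Note that $J[\rho]=\rho^{N+1}\det(-\pa_j\pa_{\ol k}\log\rho)$.

\subsection{Fillings and normalized volumes}\label{fillings}
The {\it normalized volume} of a closed point $x$ of a $d$-dimensional klt variety satisfies
\begin{equation}\label{nvol}
\hvol(x)=\inf_{\mathfrak a}\,\lct(\mathfrak a)^d\,e(\mathfrak a),
\end{equation}
where $\mathfrak a$ runs over the $\mathfrak m_x$-primary ideals and $e$ is the multiplicity \cite{Liu}. Liu--Xu \cite{LX} proved that $\hvol(x)\le d^d$, with equality exactly at smooth points, and that the largest value at a singular threefold point is $16$. For surfaces the corresponding value is $2$. In each dimension the normalized volumes accumulate only at $0$ \cite[Theorem 1.2]{XZ}. Therefore $\nu_n<1$ and $\nu_2=16/27$. The vertex of the cone over a compact Sasaki--Einstein manifold $Y^{2d-1}$ is klt, with normalized volume $d^d\operatorname{Vol}(Y)/\operatorname{Vol}(S^{2d-1})$; see \cite{HS, LiX}.

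Since $n\ge2$, the manifold $M$ is embeddable by Boutet de Monvel's theorem, so it bounds a domain in a projective manifold \cite{Lem}. The Remmert reduction $V$ of this domain is a normal Stein space with finitely many singular points, and these germs are algebraic by Artin's theorem. Let $X\to V$ be the {\it canonical modification} \cite[Theorem 1.31]{K}. It is an isomorphism over the regular part, $X$ has canonical singularities, and $K_X$ is relatively ample. These spaces extend slightly beyond $M$. We fix a strictly plurisubharmonic defining function $\phi\le0$ on $\ol V$ and use the same letter for its pullbacks.

By a {\it resolution} we mean a manifold $Z$ which is obtained from $V$ by blow-ups over the singular points, dominates $X$, and has a simple normal crossing exceptional divisor $F=\bigcup F_i$. Let $s_i$ be the defining section of $F_i$, with a norm such that $|s_i|=1$ near $M$. There is a function
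\[
u_0=\textstyle\sum c_i\log|s_i|^2+(\text{smooth}),\qquad c_i>0,\quad u_0|_M=0,
\]
such that $\omega_0:=dd^cu_0$ extends from $\ol Z\setminus F$ to a K\"ahler form on $\ol Z$. To obtain it, take $-\sum c_iF_i$ relatively ample and add a large multiple of $\phi$. If $u=\sum a_i\log|s_i|^2+(\text{smooth})$ and $\Psi$ is a smooth closed $(n,n)$-form, the Poincar\'e--Lelong formula gives
\begin{equation}\label{PL}
\int_Md^cu\wedge\Psi=\int_{Z\setminus F}dd^cu\wedge\Psi+2\pi\sum a_i\int_{F_i}\Psi.
\end{equation}
For a K\"ahler form $\omega'$ and a smooth positive volume form $\Omega$ on $\ol Z$, the Dirichlet problem $(\omega'+dd^cv)^N=\Omega$, $v|_M=0$ has a solution $v\in C^\infty(\ol Z)$ with $\omega'+dd^cv>0$ whenever it has a smooth subsolution \cite{GL}.

\subsection{The Cheng--Yau metric}\label{CY}
Suppose that $X$ is smooth. We call a K\"ahler form on $X$ {\it admissible} if near each point of $\ol X$ it equals $-dd^c\log\rho$, where $\rho$ is smooth up to $M$, positive in $X$ and vanishes simply on $M$, and if
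\[
\eta:=\Ric+(N+1)\omega=-dd^c\log J[\rho]\ge0.
\]
The form $\eta$ is smooth on $\ol X$. For any defining function $r$, so is $\omega+dd^c\log r$. The latter property implies that the inverse metric is smooth up to $M$ and, in a Graham--Lee frame for $r$, satisfies
\begin{equation}\label{inverse}
g^{\a\ol\b}=rh^{\a\ol\b}+O(r^2),\quad g^{\a\ol\infty}=O(r^3),\quad
g^{\infty\ol\infty}=r^2-\kappa r^3+O(r^4),
\end{equation}
where $h_{\a\ol\b}$ is the Levi form.

Take a volume form $\Omega$ on $\ol X$ with $\omega_1:=dd^c\log\Omega/(N+1)>0$. For $t\ge0$, the equation
\[
(\omega_1+dd^c\varphi_t)^N=e^{(N+1)\varphi_t-t\phi}\,\Omega
\]
has a solution which defines a complete metric of bounded curvature, and
\begin{equation}\label{CY-asymp}
\varphi_t=-\log r_t+v_t,\qquad |\nabla^kv_t|=O(r_t^3)\quad(k\ge0)
\end{equation}
for a smooth defining function $r_t$. Here the norms are those of the complete metric, and we use $N\ge3$; see \cite{ChY, LeM, vC}. The case $t=0$ gives the Cheng--Yau metric $\omega$.

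\begin{lem}\label{approx}
For small $t>0$ there is an admissible metric $\omega+dd^cv$ with $|v|\le Ct$ and $0\le\eta\le2t\,dd^c\phi$.
\end{lem}
\begin{proof}
The metric $\omega_1+dd^c\varphi_t$ has $\eta=t\,dd^c\phi$, and $|\varphi_t-\varphi_0|\le Ct$ by the Omori--Yau maximum principle. Multiply $v_t$ by $\chi(r_t/\e)$, where $\chi=0$ near $0$ and $\chi=1$ on $[1,\infty)$. The metric becomes of the required form near $M$. The change of $\eta$ is supported in $\{r_t\le\e\}$ and is $O(r_t^3)$ in the complete metric, hence $O(\e)$ in a smooth metric on $\ol X$. Since $dd^c\phi>0$ near $M$, it suffices to take $\e$ small.
\end{proof}

\section{Proof of Theorem \ref{main-thm}}
We write $y=y(M)$ and assume throughout that $y>0$.

\subsection{Smoothness of the filling}
We first show that the Yamabe constant bounds integrability exponents of plurisubharmonic functions.

\begin{lem}\label{integrability}
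Let $Z$ be a resolution and $W=(\sum|\sigma_j|^2)^{1/k}$, where $\sigma_j\in H^0(\ol Z,kK_Z)$ have common zero set $F$. Let $\psi$ be plurisubharmonic on $Z$ and smooth on $\ol Z\setminus F$, with $\psi\to-\infty$ along $F$ and $\psi|_M=0$. If $\g>0$ and $\int_Ze^{-\g\psi}W=\infty$, then
\[
Ny\le\g\,m(\psi)^{1/N},\qquad m(\psi):=(2\pi)^{-N}\int_Md^c\psi\wedge(dd^c\psi)^n.
\]
\end{lem}
\begin{proof}
We construct contact forms depending on positive parameters $t,\e,\tau$. The symbol $o(1)$ refers to the limits $t\to0$, $\e\to0$, $\tau\to\infty$, taken in this order.
\bigskip

\underline{Step 1}.\ Let $\chi_\tau$ be a smooth convex function which is constant near $-\infty$ and is the identity on $[-\tau,\infty)$. Set
\[
\psi_\tau:=\chi_\tau(\psi),\quad W_t:=\bigl(W^k+t(\omega_0^N)^k\bigr)^{1/k},\quad
L:=\int_Ze^{-\g\psi_\tau}W_t.
\]
Then $L\to\infty$ as $\tau\to\infty$. We solve
\[
\omega^N=(2\pi)^NL^{-1}e^{-\g\psi_\tau}W_t,\qquad \omega=\e\omega_0+dd^cv,\quad v|_M=0.
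\]
For small $t$, the right-hand side is less than $(\e\omega_0)^N$ on a fixed neighborhood of $F$. Hence a large multiple of $\phi$, independent of $t$, is a subsolution. Thus $v$ exists, and it is bounded uniformly in $t$ by the maximum principle.

Put $u:=\e u_0+v$. By Hopf's lemma, $\theta:=d^cu|_{TM}$ is a contact form. The class of $\omega$ on $F_i$ is $\e[\omega_0]$, so \eqref{PL} gives $\int_Mdv_\theta=1+o(1)$.

Let $h_t:=t(\omega_0^N)^k/W_t^k$. Then $0\le h_t\le1$, and $h_t\to0$ locally uniformly on $\ol Z\setminus F$. Since $\log W$ is plurisubharmonic, we have $dd^c\log W_t\ge-Ch_t\omega_0$, and hence
\[
\Ric\le\Theta:=\g\,dd^c\psi_\tau+Ch_t\omega_0,\qquad\Theta\ge0.
\]
The mass of $\omega_0\wedge\omega^n$ is bounded by \eqref{PL} and H\"older's inequality on $M$. The integral of $|u_0|\,\omega_0\wedge\omega^n$ near $F$ is bounded uniformly in $t$ by the Chern--Levine--Nirenberg inequality. Therefore $\int h_t\,\omega_0\wedge\omega^n\to0$ as $t\to0$. Since $d^c\psi|_{TM}$ is a positive multiple of $\theta$, H\"older's inequality gives
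\begin{equation}\label{Theta}
\int_Z\Theta\wedge\omega^n=\g\int_Md^c\psi\wedge(d\theta)^n+o(1)
\le(2\pi)^N\g\,m(\psi)^{1/N}+o(1).
\end{equation}

\underline{Step 2}.\ Let $P:=|\pa u|^2$ on $\ol Z\setminus F$, and fix $c>0$. Since $u_{j\ol k}=g_{j\ol k}$, we have
\begin{gather*}
\Delta P=|u_{jk}|^2+N+R_{j\ol k}u^ju^{\ol k},\\
|\pa P|^2\le(|u_{jk}|+1)^2P\le(P+c)\bigl(|u_{jk}|^2+P/c\bigr).
\end{gather*}
As $\Theta$ and $\Theta-\Ric$ are nonnegative, it follows that
\begin{equation}\label{bochner}
\Delta\log(P+c)\ge\frac{R_{j\ol k}u^ju^{\ol k}}{P+c}-\frac1c
\ge-\tr_\omega(\Theta-\Ric)-\frac1c.
\end{equation}
The function $H:=\log(P+c)+2\sum\log|s_i|^2$ tends to $-\infty$ along $F$, and $\Delta H$ is bounded below. Applying Stokes' theorem to $\chi_j(H)$ and letting $j\to\infty$, we obtain
\[
\int_Md^cH\wedge\omega^n\ge\int_{Z\setminus F}dd^cH\wedge\omega^n.
\]
By \eqref{PL}, the terms $\log|s_i|^2$ contribute $O(\e^n)$. With $\sigma:=\theta\wedge(d\theta)^{n-1}$, the same formula gives $\int_M\Ric\wedge\sigma=\int_Z\Ric\wedge\omega^n+O(\e^n)$. Both errors depend only on cohomology classes. Hence \eqref{Theta} and \eqref{bochner} yield
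\begin{equation}\label{I}
\begin{aligned}
I&:=\int_M\Ric\wedge\sigma-\int_Md^c\log(P+c)\wedge(d\theta)^n\\
&\le(2\pi)^N\g\,m(\psi)^{1/N}+O(1/c)+o(1).
\end{aligned}
\end{equation}

\underline{Step 3}.\ For $\rho=-u$ we have $J[\rho]=(P-u)\det g$ and $\kappa=1/P$. Multiply \eqref{li-luk} by $w:=P/(P+c)$ and integrate by parts on $M$. The result is
\begin{equation}\label{boundary}
\begin{aligned}
&\frac1n\int_MwR\,\theta\wedge(d\theta)^n-\int_Mdw\wedge d^c\log P\wedge\sigma\\
&\qquad=I+\int_M\frac{N+1}{P+c}\,\theta\wedge(d\theta)^n-\int_M(1-w)\Ric\wedge\sigma.
\end{aligned}
\end{equation}
Define $\U$ on $M$ by $P=Le^{(N+1)\U}$. The identity $P\omega^N=N\,du\wedge d^cu\wedge\omega^n$ shows that $\theta_0:=e^{-\U}\theta$ depends only on $W_t|_M$. In particular, it converges smoothly to a contact form as $t\to0$. We regard $w$ as an increasing function of $\U$. By \eqref{R-trans}, the left-hand side of \eqref{boundary} equals
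\begin{equation}\label{weighted}
(2\pi)^NN\int_Me^{n\U}\Bigl(\frac{R_0}{nN}w+\Bigl(w+\frac{w'}{N}\Bigr)|\pa_b\U|^2\Bigr)dv_{\theta_0}.
\end{equation}
Put $\varphi:=e^{n\U/2}$ and $\widetilde\varphi:=\int_0^\varphi\sqrt w\,d\varphi$. We have
\[
1-w=\frac{c}{c+L\varphi^{2(N+1)/n}},
\]
where the exponent exceeds $2$ and $L\to\infty$. Thus $\varphi-\widetilde\varphi$ and $(1-w)\varphi^2$ tend to $0$ uniformly. Moreover, $\|\varphi\|_{2N/n}=1+o(1)$ with respect to $\theta_0$. Hence \eqref{weighted} is at least
\[
(2\pi)^NN\mathcal{E}(\widetilde\varphi)+o(1)\ge(2\pi)^NNy+o(1).
\]
The form $\Ric=\g\,dd^c\psi-dd^c\log W_t$ is uniformly bounded along $M$, so the last term of \eqref{boundary} is $o(1)$. We now apply \eqref{I} and let $c\to\infty$.
\end{proof}

\begin{prop}\label{smooth}
Every point $x\in X$ satisfies $\hvol(x)\ge N^Ny^N$. In particular, $X$ is smooth if $y^N>\nu_n$.
\end{prop}
\begin{proof}
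We may assume that $x$ lies over a singular point $o\in V$. For an $\mathfrak m_x$-primary ideal $\mathfrak a$, set $\mathfrak b_j:=\mathfrak a^j\cap\mathcal O_{V,o}$. This is a graded sequence of $\mathfrak m_o$-primary ideals, and the colength of $\mathfrak b_j$ is at most that of $\mathfrak a^j$. By the equality of volume and multiplicity \cite[Theorem 3.8]{LM},
\begin{equation}\label{mult}
\lim_{j\to\infty}e(\mathfrak b_j)/j^N\le e(\mathfrak a).
\end{equation}

Fix $j$, and take a resolution on which $\mathfrak b_j$ becomes $\mathcal O(-F')$. Let $b_i$ be global generators of the ideal sheaf $\mathfrak b_j$, and set
\[
\psi_0:=\log\textstyle\sum|b_i|^2+\e u_0+\chi+A\phi.
\]
Here $\chi$ is smooth, supported near $M$, and chosen so that $\psi_0|_M=0$. For a large $A$ independent of $\e$, the form $\omega':=dd^c\psi_0$ extends to a K\"ahler form on $\ol Z$. Solve $(\omega'+dd^cv)^N=\e(\omega')^N$ with $v|_M=0$; the function $0$ is a subsolution. By \eqref{PL}, $\psi:=\psi_0+v$ satisfies $m(\psi)\to F'\cdot(-F')^n=e(\mathfrak b_j)$ as $\e\to0$.

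Take sections $\sigma_p$ generating $kK_X$ on $\ol X$ and functions $g_q$ generating the ideal of the singular set of $V$. Since $X$ is canonical, $W:=(\sum|g_q\sigma_p^l|^2)^{1/(kl)}$ is as in Lemma \ref{integrability}. Let $E$ be a divisor over $X$ computing $\lct(\mathfrak a)$, with log discrepancy $A_X(E)$. At a general point of $E$, the form $W$ vanishes like $|s_E|^{2(A_X(E)-1+O(1/l))}$. Hence $\int e^{-\g\psi}W=\infty$ if $j\g>\lct(\mathfrak a)$ and $l$ is large. The lemma gives $Ny\le\lct(\mathfrak a)\,e(\mathfrak b_j)^{1/N}/j$, and we conclude by \eqref{mult} and \eqref{nvol}.
\end{proof}

\subsection{Sharp Sobolev inequalities}
From now on $X$ is smooth. We set $d\mu_s:=\binom sNd\mu$.

\begin{prop}\label{sobolev}
For every integer $s\ge N$ and every real $u\in C_c^\infty(X)$, the Cheng--Yau metric satisfies
\begin{equation}\label{sob}
\int_X\Bigl(\frac4{s^2}|\pa u|^2+\Bigl(1-\frac{2N}s\Bigr)u^2\Bigr)d\mu_s
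\ge y^{\frac N{s+1}}\Bigl(\int_X|u|^{2+\frac2s}d\mu_s\Bigr)^{\frac s{s+1}}.
\end{equation}
\end{prop}

On the ball, equality holds for $u=(1-|z|^2)^{s/2}$. For the proof we first take an admissible metric $\omega=-dd^c\log\rho$, and define locally over $\ol X$
\[
X_m:=\{(z,\zeta)\mid\zeta\in\mathbb{C}^m,\ |\zeta|^2<\rho(z)\},\qquad M_m:=\pa X_m.
\]
The form $-dd^c\log(\rho-|\zeta|^2)$ is K\"ahler, and $J[\rho-|\zeta|^2]=J[\rho]$. Hence $M_m$ is strictly pseudoconvex, and this metric is admissible with the same form $\eta$.

Two choices of $\rho$ differ by a factor $|e^h|^2$ with $h$ holomorphic, and $\zeta\mapsto e^h\zeta$ identifies the corresponding pieces of $X_m$. These identifications are unique only up to the action of the torus $T^m$ on $\zeta$. This causes no difficulty, since we use only $T^m$-invariant functions and tensors. They are globally defined, and a partition of unity on $\ol X$ reduces integration, Stokes' theorem and the estimates of \S\ref{yamabe} to the local pieces. Let $y_m$ be the twisted Yamabe constant of $M_m$ among $T^m$-invariant functions.

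\begin{lem}\label{suspension}
If $y_m>0$, then $y_{m+1}\ge\min\bigl\{1,\ y_m^{(N+m)/(N+m+1)}\bigr\}$.
\end{lem}
\begin{proof}
The space $X_{m+1}$ is obtained from $X_m$ as $X_1$ is from $X$, and every object below inherits the torus invariance. It therefore suffices to write the proof for $m=0$.

Assume that $\lambda:=y_1<1$. By \S\ref{yamabe}, $M_1$ has an invariant contact form $\widehat\theta$ with $\int dv_{\widehat\theta}=1$ and $\widehat R^\eta=N(N+1)\lambda$. Over $X$ we also have the contact form $\theta_1:=d^c\log(|\zeta|^2/\rho)$. It satisfies $d\theta_1=\omega$, so its twisted scalar curvature is $\tr_\omega(\Ric-\eta)=-N(N+1)$. Write $\widehat\theta=r\theta_1$. The form $\rho\theta_1$ is a smooth contact form on $M_1$, and invariant smooth functions on $M_1$ are smooth on $\ol X$. Hence $r=e^\U\rho$ is a smooth defining function of $X$. Set
\[
f:=1/r,\qquad P:=|\pa f|^2/f,\qquad b:=(f-P+\lambda)/2.
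\]
By \eqref{R-trans} in CR dimension $N$, the conditions on $\widehat\theta$ read
\begin{equation}\label{f-eq}
\Delta f=(N+1)P+Nb,\qquad\int_Xf^{-N-1}d\mu=1.
\end{equation}

\underline{Step 1}.\ We derive a divergence identity. Define
\begin{gather*}
E_{j\ol k}:=f_{j\ol k}-f_jf_{\ol k}/f-(P+b)g_{j\ol k},\\
D_j:=f_{jk}f^k/f,\qquad E_j:=E_{j\ol k}f^{\ol k}/f,\qquad G_j:=(b-\lambda)f_j/f.
\end{gather*}
Then $E_{j\ol k}/f$ is the trace-free part of $(\log f)_{j\ol k}$, and
\begin{equation}\label{logf}
\Delta\log f=N-N(b-\lambda)/f.
\end{equation}
Differentiating the definition of $b$, \eqref{f-eq} and \eqref{logf}, we obtain
\begin{equation}\label{b-der}
\begin{gathered}
2b_j=G_j-D_j-E_j,\\
\nabla^kf_{jk}=-(N+2)b_j+\eta_{j\ol k}f^{\ol k},\qquad
f\nabla^{\ol k}(E_{j\ol k}/f)=n(G_j-b_j).
\end{gathered}
\end{equation}
For a $(1,0)$-form $a$, write $\langle a\rangle:=\re a_jf^j$ and $\mathcal D a:=f^{N+1}\re\nabla^j(f^{-N}a_j)$. By \eqref{f-eq} and \eqref{b-der}, we have $\mathcal D(\pa f/f)=Nb$ and
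\begin{align*}
\mathcal DD&=|f_{jk}|^2+\eta_{j\ol k}f^jf^{\ol k}-(N+2)\langle\pa b\rangle-(N+1)\langle D\rangle,\\
\mathcal DE&=|E_{j\ol k}|^2+n\langle G-E-\pa b\rangle,\\
\mathcal DG&=\langle\pa b\rangle+Nb(b-\lambda).
\end{align*}
Set $a:=D+\frac{N+1}nE+G$. The bracketed terms in $\mathcal Da$ cancel by the first equation of \eqref{b-der}, and we get
\begin{equation}\label{identity}
\mathcal Da=|f_{jk}|^2+\frac{N+1}n|E_{j\ol k}|^2+\eta_{j\ol k}f^jf^{\ol k}+Nb(b-\lambda)\ge Nb(b-\lambda).
\end{equation}

\underline{Step 2}.\ We compute the boundary terms. Let $\theta:=-d^cr|_{TM}$ and $\Pi:=dd^c\U$, so that $dd^c\log f=\omega-\Pi$. By \eqref{inverse} and \eqref{logf}, $b$ is smooth up to $M$, where
\begin{equation}\label{b-bdry}
b-\lambda=\frac1N\tr_\theta\Pi=\frac{\kappa-\lambda}2.
\end{equation}
Here $\kappa$ is the transverse curvature of $r$. The same expansions show that
\[
\langle\pa b\rangle/P\to0,\qquad\langle E\rangle/P\to b-\lambda,\qquad\langle G\rangle/P\to b-\lambda
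\]
at $M$. Hence $\langle D\rangle/P\to0$ by \eqref{b-der}, and $\langle a\rangle/P\to(2N/n)(b-\lambda)$. Next,
\[
\log J[r]=\log J[\rho]+(N+1)\U-r\tr_\theta\Pi+O(r^2),
\]
so \eqref{li-luk} and \eqref{b-bdry} give
\begin{equation}\label{R-bdry}
R^\eta=nN\kappa-2N\tr_\theta\Pi=nN\lambda-2N(b-\lambda).
\end{equation}

\underline{Step 3}.\ Applying Stokes' theorem on $\{r\ge\e\}$ and letting $\e\to0$, we have
\[
\int_Xf^{-N-1}\mathcal Da'\,d\mu=N\int_M\lim\frac{\langle a'\rangle}P\,dv_\theta
\]
for $a'=\pa f/f$ and for $a'=a$. Put $v:=\int_Mdv_\theta$ and $S:=(nN)^{-1}\int_MR^\eta dv_\theta$. The first case gives $v=\int bf^{-N-1}d\mu$. The second case, with \eqref{identity}, \eqref{R-bdry} and the Cauchy--Schwarz inequality, gives
\[
N^2(\lambda v-S)\ge N\int_Xb(b-\lambda)f^{-N-1}d\mu\ge N(v^2-\lambda v).
\]
Since $S\ge y_0v^{n/N}$, the arithmetic--geometric mean inequality yields
\[
(N+1)\lambda\ge Ny_0v^{-1/N}+v\ge(N+1)y_0^{N/(N+1)}.\qedhere
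\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{sobolev}]
For the metric of Lemma \ref{approx}, we have $y-Ct\le y_0\le1$. Lemma \ref{suspension} gives $y_m\ge y_0^{N/(N+m)}$ for all $m$. Let $m=s-N+1$, so that $M_m$ has CR dimension $s$. Over $X$, the contact form $\theta_m:=d^c\log(|\zeta|^2/\rho)$ makes $M_m$ locally a circle bundle over $X\times\mathbb{CP}^{m-1}$ with $d\theta_m=\omega+dd^c\log|\zeta|^2$. Hence
\[
R^\eta=m(m-1)-N(N+1)=(s+1)(s-2N),
\]
and $dv_{\theta_m}$ pushes forward to $d\mu_s$. Taking $u$ as a test function on $M_m$, we obtain \eqref{sob} for the admissible metric, with $y_0$ in place of $y$. As $t\to0$ the potentials converge uniformly, so $\omega^N$ and $\omega^{N-1}$ converge weakly by the Bedford--Taylor theorem. Thus \eqref{sob} passes to the limit.
\end{proof}

\subsection{Bounded geometry}
In the rest of this section we assume $y^N\ge\nu_n+\delta$ and use the Cheng--Yau metric. The constants $c,C>0$ depend only on $n$ and $\delta$. For $x\in X$, let $\ell$ be the distance from $x$. By Bishop's inequality and a cutoff, \eqref{sob} applies to $e^{-s\ell^2/2}$ and $(\cosh\ell)^{-s}$ when $s$ is large.

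\begin{prop}\label{bounded}
We have $\b:=\sup_X|B|\le C$ and $\operatorname{inj}(X)\ge c$.
\end{prop}
\begin{proof}
We use a Gaussian to estimate volumes, as in \cite{BCL}. Put $I_s:=\int e^{-s\ell^2}d\mu_s$ and $u^2:=e^{-s\ell^2}/I_s$. The Laplacian comparison theorem gives $\Delta\ell^2\le N+C\ell^2$ as distributions. Integrating by parts, we get $a:=\int\ell^2u^2d\mu_s\le N/(s-C)$. By \eqref{sob} and Jensen's inequality,
\[
\Bigl(1-\frac{2N}s+a\Bigr)^{s+1}\ge y^N\exp\int u^2\log u^2\,d\mu_s=\frac{y^Ne^{-sa}}{I_s}.
\]
Hence
\begin{equation}\label{gauss}
I_s\ge y^Ne^{-C/s}
\end{equation}
for all large integers $s$. By the Bishop--Gromov inequality, every ball of radius $l\le1$ has volume at least $cl^{2N}$. By \cite{CGT}, it remains to bound the curvature.

Suppose that a sequence $X_j$ has $K_j:=\sup|{\rm Rm}|\to\infty$. Multiply the metrics by $K_j$, and take base points where $|{\rm Rm}|\ge K_j/2$. A subsequence converges smoothly to a complete, non-flat, Ricci-flat K\"ahler manifold. Using \eqref{gauss} with $s/K_j\to\tau$, we see that the limit satisfies
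\[
\frac{\tau^N}{N!}\int e^{-\tau\ell^2}d\mu\ge\nu_n+\delta\qquad(\tau>0).
\]
As $\tau\to0$, the left-hand side tends to the asymptotic volume ratio, which therefore lies in $(\nu_n,1)$.

Consider a tangent cone at infinity and its iterated tangent cones. Among those which are not Euclidean, choose one with a Euclidean factor of maximal dimension. By \cite{CC, CCT}, it is $\mathbb{C}^{N-d}\times C(Y)$, where $d\ge2$ and $Y$ is a smooth Sasaki--Einstein manifold. By the Bishop--Gromov inequality, its volume ratio also lies in $(\nu_n,1)$. This ratio is $\hvol/d^d$ for the vertex of $C(Y)$, which contradicts the definition of $\nu_n$.
\end{proof}

Since the metric is Einstein, $B$ satisfies an equation $\nabla^*\nabla B={\rm Rm}*B$. Elliptic estimates now give $|\nabla B|\le C\b$.

\subsection{Geodesic spheres}
The main point in the remaining argument is that the area of geodesic spheres has no term linear in $B$, at any radius. For small spheres, compare \cite{GLiu}.

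On the universal cover, let $\ell$ be the distance from a lift of $x$, and put $t:=\sinh^2\ell$ and $f:=1+t$. For a function $\varphi$, define $\ol\varphi(t)$ by
\[
\int_{\{t\le t_1\}}\varphi\,d\mu=\int_0^{t_1}\ol\varphi\,Nt^ndt.
\]
On complex hyperbolic space $\ol1=1$. In general we write $\ol1=1+h$.

\begin{lem}\label{area}
There are $t_0,\b_0>0$, depending only on $n$ and $\delta$, such that
\[
h(t)=-\frac q{10}t^2+O\bigl(\b^2t^{5/2}(1+t)^C\bigr),\qquad c|B(x)|^2\le q\le C\b^2.
\]
This holds for $t\le t_0$, and for all $t$ if $\b\le\b_0$.
\end{lem}
\begin{proof}
We take $t_0$ so that $\{t\le t_0\}$ lies within the injectivity radius of $X$, and $\b_0$ so that the sectional curvature is at most $-1/2$ when $\b\le\b_0$. Then $f$ is smooth in the range considered. Set
\begin{gather*}
T_{j\ol k}:=f_{j\ol k}-fg_{j\ol k}-f_jf_{\ol k}/f,\qquad Q:=|f_{jk}|^2+|T_{j\ol k}|^2,\\
\tau:=T_j{}^j=\Delta f-(N+1)f+1,\qquad e:=T_{j\ol k}f^jf^{\ol k}/f.
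\end{gather*}
Let $\mathsf S$ be the shape operator of the geodesic spheres, and $\mathsf S_0$ its value in complex hyperbolic space. Then $f_{jk}$ and $T_{j\ol k}$ are the components of $\sinh(2\ell)(\mathsf S-\mathsf S_0)$. Along the geodesic with initial vector $v$, the Riccati equation and its comparison theorem give
\[
|\mathsf S-\mathsf S_0|\le C\b\min\{\ell,1\},\qquad
\mathsf S-\mathsf S_0=-\frac\ell3B_x(\cdot,v)v+O(\b\ell^2).
\]
A curvature tensor is determined by its Jacobi operators. Hence
\begin{equation}\label{Q}
Q\le C\b^2t^2,\qquad\ol Q=qt^2+O(\b^2t^{5/2})\quad(t\le t_0)
\end{equation}
with $q$ as in the statement; the first bound holds in the whole range.

Differentiating $|\pa f|^2=f^2-f$ gives $f_{jk}f^k=-T_{j\ol k}f^{\ol k}$. Applying the Bochner formula to the same equation gives
\begin{equation}\label{riccati}
2t(1+t)\pa_t\tau+\tau+2e+Q=0,
\end{equation}
where we used $\re\varphi_jf^j=t(1+t)\pa_t\varphi$. The Einstein equation gives $\nabla^kf_{jk}=\tau_j$. We apply the divergence theorem on $\{t\le t_1\}$ to $f_j$, $\tau f_j$ and $f_{jk}f^k$, and differentiate in $t_1$. Using \eqref{riccati}, we obtain
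\begin{align}
t(1+t)h'&=\ol\tau,\label{ode1}\\
2t(1+t)\ol\tau'+\ol\tau&=-2\ol e-\ol Q+2\ol{\tau^2},\label{ode2}\\
2(1+t)(t^n\ol e)'&=t^n\bigl(\ol\tau+\ol{|T_{j\ol k}|^2}-\ol{|f_{jk}|^2}\bigr).\label{ode3}
\end{align}
This is a linear system for $(h,\ol\tau,\ol e)$ whose inhomogeneous terms are $O(\ol Q)$.

For $t\le t_0$ we have $e=O(\b t^2)$, so $\tau=O(\b t^2)$ by \eqref{riccati}. Thus $A:=\sup_{t\le t_0}|\ol\tau|/t^2$ is finite. Equation \eqref{ode3} gives $|\ol e|\le C(A+\b^2)t^3$, and then \eqref{ode2} gives $A\le C(t_0A+\b^2)$. For small $t_0$, we conclude that $A\le C\b^2$. Now \eqref{Q} and \eqref{ode2} imply $\ol\tau=-qt^2/5+O(\b^2t^{5/2})$, and \eqref{ode1} proves the claim for $t\le t_0$.

For $t\ge t_0$ and $\b\le\b_0$, the system has coefficients $O(1/t)$ when solved for the derivatives. Its initial values are $O(\b^2)$, and its inhomogeneous terms are $O(\b^2t^C)$ by \eqref{Q} and Bishop's inequality. Gronwall's inequality finishes the proof.
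\end{proof}

We now return to $X$ and define $t$ by the distance from $x$ in $X$. Write the push-forward of $d\mu$ by $t$ as $(1+k)Nt^ndt$. Then $k=h$ for $t\le t_0$, and $|k|\le C(1+t)^C$ everywhere. We introduce the probability measure and the function
\[
dp:=\binom sNNt^n(1+t)^{-s-1}dt,\qquad
\mathcal K:=1+\frac{2(s+1)}s\bigl((s-N)t-N\bigr).
\]
For $u=(1+t)^{-s/2}$, the inequality \eqref{sob} reads $A_1^{s+1}\ge y^NA_0^s$, where
\[
A_0=1+\int k\,dp,\qquad(s+1)(A_1-A_0)=\int(\mathcal K-1)k\,dp.
\]
Since $\log z\le z-1$, we have
\[
N\log y\le(s+1)\log\frac{A_1}{A_0}+\log A_0\le(s+1)\frac{A_1-A_0}{A_0}+A_0-1.
\]
Multiplying by $A_0$, which is bounded for large $s$, we obtain
\begin{equation}\label{test}
-C(1-y)\le\int\mathcal Kk\,dp+\Bigl(\int k\,dp\Bigr)^2.
\end{equation}
As $s\to\infty$, the variable $st$ converges, with all moments, to the Gamma distribution with shape parameter $N$. We have
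\begin{gather*}
\int\mathcal Kt^2dp\sim\frac{5N(N+1)}{s^2},\qquad
\int(1+|\mathcal K|)\,t^a(1+t)^Cdp=O(s^{-a}),\\
\int_{t\ge t_0}(1+|\mathcal K|)(1+t)^Cdp=O(e^{-cs}).
\end{gather*}

First choose $x$ with $|B(x)|\ge\b/2$, and use Lemma \ref{area} for $t\le t_0$. Then \eqref{test} gives $\b^2\le Cs^2(1-y+e^{-cs})$ for all large $s$. Hence $\b\le\b_0$ if $1-y$ is less than a constant depending only on $n$ and $\delta$. If $1-y$ is at least this constant, Theorem \ref{main-thm} follows from Propositions \ref{smooth} and \ref{bounded}. So we may assume $\b\le\b_0$.

Now let $x$ be arbitrary. Lemma \ref{area} holds for all $t$. The function $h-k\ge0$ measures the complement of the Dirichlet domain centered at the lift of $x$, and it vanishes for $t\le t_0$. Put $\Lambda:=\int(h-k)dp$. For large $s$ we have $\Lambda\le1/2$, and $\mathcal K\ge2$ on $\{t\ge t_0\}$. The right-hand side of \eqref{test} is then at most $\int\mathcal Kh\,dp+2(\int h\,dp)^2-\Lambda$. Therefore
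\[
cs^{-2}|B(x)|^2+\Lambda\le C(1-y)+Cs^{-5/2}\b^2.
\]
Fixing a large $s$ and taking the supremum over $x$, we get $\b^2\le C(1-y)$. It follows that $\Lambda\le C(1-y)$ for every $x$.

Finally, suppose that the injectivity radius $L\ge c$ at $x$ is finite. Since the curvature is negative, there is a second lift of $x$ at distance $2L$ from the first. The ball of radius $\min\{L,1\}$ about it lies outside the Dirichlet domain, so $\Lambda\ge ce^{-4(s+1)L}$. Together with $L\ge c$, this gives $L\ge C^{-1}\log(1/(1-y))$. Theorem \ref{main-thm} is proved.

\section{Proof of Theorem \ref{sphere-thm}}
By Theorem \ref{main-thm}, we can choose $\e_n$ so that $X$ is smooth and has sectional curvature at most $-1/2$.

Let $r=r_0$ be as in \eqref{CY-asymp}. We claim that $f:=1/r$ is strictly convex near $M$. For the metric $\omega_1-dd^c\log r$, we have $f_{j\ol k}\ge fg_{j\ol k}/2$ near $M$. By \eqref{inverse}, the vector field $f^j$ is smooth up to $M$. Hence so is $\ol\pa f^j$, and $|f_{jk}|=O(r^{-1/2})=o(f)$. The term $v_0$ in \eqref{CY-asymp} changes the Hessian by $o(f)$. This proves the claim.

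For large $c$, the function $\max\{f,c\}$ is therefore convex and proper, and $K:=\{f\le c\}$ is compact and totally convex. The group $\pi_1(X)$ acts cocompactly on the preimage of $K$, which is a convex subset of the universal cover. Hence $\pi_1(X)$ is hyperbolic. It is torsion-free since $X$ is aspherical. Thus it is trivial, infinite cyclic, or non-elementary.

The map $\pi_1(M)\to\pi_1(X)$ is surjective. Indeed, $u_0\colon\ol Z\setminus F\to(-\infty,0]$ is proper and strictly plurisubharmonic, so a Morse perturbation of $-u_0$ has only critical points of index at least $N$. Hence $\pi_1(M)=\pi_1(Z\setminus F)$. The manifold $Z\setminus F$ is the complement of a proper analytic subset of $X$, so its fundamental group surjects onto $\pi_1(X)$. In the non-elementary case we obtain (iii).

If $\pi_1(X)=\mathbb{Z}$, a generator is represented by a closed geodesic in $K$. Its normal exponential map is a diffeomorphism, and its normal bundle is trivial since $X$ is orientable. By convexity, each normal ray crosses a high level set of $f$ exactly once, and does so transversally. This gives (ii).

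If $X$ is simply connected, let $\ell$ be the distance from a point of $K$. For $0\le a\le1$, the function $(1-a)\ell^2+af$ is strictly convex outside $K$, hence strictly plurisubharmonic there, and its radial derivative is positive. Its level sets at a fixed high level form an isotopy of strictly pseudoconvex hypersurfaces from a geodesic sphere to a level set of $r$. The level sets of $r$ connect the latter to $M$. All geodesic spheres are strictly pseudoconvex, and the small ones are strictly convex in a holomorphic chart, where they can be deformed to a round sphere. With Gray's stability theorem, this gives (i). Theorem \ref{sphere-thm} is proved.

\section{Examples}\label{examples}
\subsection{The ordinary double point}
Let $M$ be the link of $\{\sum z_j^2=0\}\subset\mathbb{C}^4$. It carries a Sasaki--Einstein structure whose volume is $16/27$ times that of $S^5$. Such a contact form is a Yamabe minimizer \cite[Lemma 2.1]{ST}, so $y(M)^3=16/27$. The singularity is canonical, so the cone is its own canonical modification. A smooth filling with a Cheng--Yau metric would have relatively ample canonical bundle, contradicting the uniqueness of the canonical modification. Thus the threshold in Theorem \ref{main-thm} cannot be lowered in dimension five.

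\subsection{Deformations of the CR sphere}
Let $H:=\re(z_1^2\ol z_2^2)$, and let $M_a$ be the component of $\{|z|^2+aH=1\}$ near the sphere. We show that
\[
1-y(M_a)\le Ca^2,\qquad\sup|B|\ge c|a|
\]
for small $a$. Hence the exponent in Theorem \ref{main-thm} is optimal.

By Gray's theorem, we may fix the standard contact form and vary only the complex structure. Then $\mathcal E_a=\mathcal E_0+a\dot{\mathcal E}+O(a^2)$ as bounded quadratic forms on the Folland--Stein space. For a fixed contact form, the first variation of the total scalar curvature is a pairing with the Tanaka--Webster torsion. The extremals on the sphere are torsion-free, so $\dot{\mathcal E}$ vanishes on them. If $\mathcal E_0(w)=1$ and $w$ has distance $\sigma$ from the set of extremals, Loiudice's stability inequality \cite{Lo} gives
\[
\mathcal E_a(w)-\|w\|_{2N/n}^2\ge c\sigma^2-C|a|\sigma-Ca^2\ge-C'a^2.
\]
This proves the first estimate.

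The Cheng--Yau potential depends smoothly on $a$ by the implicit function theorem. Its derivative $\dot\varphi$ at $a=0$ is the solution of $\Delta\dot\varphi=(N+1)\dot\varphi$ on the ball with $(1-|z|^2)\dot\varphi=H$ on the sphere. By $U(N)$-equivariance, $\dot\varphi=H(z)\Phi(|z|^2)$, where $\Phi$ is a nonzero solution of a hypergeometric equation and is regular at $0$. The other exponent at $0$ is negative, so $\Phi(0)\neq0$. Thus the derivative of $B(0)$ at $a=0$ is a nonzero multiple of $\pa_j\pa_{\ol k}\pa_l\pa_{\ol m}H$, which proves the second estimate.

\end{document}
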